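\documentclass[leqno,letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bR}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\be}{\mathbf e}
\newcommand{\Blocked}{\text{\tt Blocked}}
\newcommand{\Nucleus}{\text{\tt Nucleus}}
\newcommand{\Seeds}{\text{\tt Seeds}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

\title{Competing bootstrap percolation on the two-dimensional lattice:\\
clustering, domain growth and the critical bias}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let occupied and empty sites of $\bZ^2$ both spread by the threshold-$2$ bootstrap rule. At rate $1$, each site adopts the majority state of its neighbors, and a tie is resolved in favor of occupation with probability $\alpha$. For $\alpha=1/2$ this is the zero-temperature Glauber dynamics of the Ising model. We prove that this dynamics clusters: started from any uniform product measure, the probability that two neighbors disagree tends to $0$. From density $1/2$, its law therefore converges to the even mixture of the two constant states, which settles a question left open by Camia, De Santis and Newman. We also show that domains have diameter at least $t^{1/3-o(1)}$ at most times $t$. Finally, the value $\alpha=1/2$ is exactly critical: for every $\alpha>1/2$, occupation takes over the lattice, even from a slight minority. The main tool is an inequality that bounds the total perimeter of small clusters by the rate of entropy production.
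\end{abstract}

\section{Introduction}

Threshold rules are among the simplest models for the spread of a signal through a network: a site adopts the signal once enough of its neighbors carry it. With threshold $2$ on $\bZ^2$ this is classical bootstrap percolation, in which an arbitrarily sparse random set of occupied sites takes over the lattice \cite{vE}. One would like to know what can stand in the way of such growth. Gravner and McDonald \cite{GM} placed permanent obstacles on the lattice. Gravner and Sivakoff \cite{GS}, whose paper is our starting point, reduced bootstrap percolation on a lattice of densely connected communities to threshold growth on $\bZ^2$, with poorly seeded communities as the obstacles, and found when the final density has a sharp transition. In both papers, a region survives because its convex corners are pinned.

In those models the empty state only resists. Here we remove the pins and let it spread by the same rule as the occupied state. The resulting competition is the zero-temperature Ising model, which is one of the main reasons for the interest in bootstrap percolation \cite{FSS,Mor2}. Bootstrap methods apply to it when one of the two states is rare. Our subject is the case when neither is.

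The process $\omega_t\in\{0,1\}^{\bZ^2}$, $t\ge0$, has two parameters, a density $p\in(0,1)$ and a \emph{bias} $\alpha\in[0,1]$. Sites in state $1$ are \emph{occupied}, the others are \emph{empty}, and we regard $\omega_t$ also as the set of its occupied sites. At time $0$ the sites are occupied independently with probability $p$. Each site is then updated at the rings of its own Poisson clock of rate $1$. It becomes occupied if at least three of its four neighbors are occupied, and empty if at most one is. If exactly two are, it becomes occupied with probability $\alpha$ and empty otherwise. For $\alpha=1$, two occupied neighbors always suffice, as in bootstrap percolation. For $\alpha=1/2$, which we call the \emph{fair rule}, the two states play symmetric roles.

The fair rule is the standard model of coarsening. The physical picture \cite{Bra} is that, for $p=1/2$, the plane at time $t$ is divided into domains of size $t^{1/2}$, whose boundaries move by curvature. The motion of a single large droplet is well understood \cite{CSS,LST}, but much less has been proved for a random initial state. If $p$ is close to $1$, every site is eventually occupied forever \cite{FSS}; see \cite{Mor1} for high dimensions and \cite{DEKNS} for a variant with frozen sites. If $p=1/2$, every site changes its state infinitely often \cite{NNS}. For this density, Camia, De Santis and Newman \cite{CDN} proved that the diameter of the cluster of the origin diverges, and that every weak limit point of $\omega_t$ is concentrated on absorbing states. Besides the two constant states, these are the configurations made of infinite horizontal or vertical stripes of width at least $2$. Whether the stripes keep a positive weight was left open, and to our knowledge has remained so. Nor are we aware of any polynomial lower bound on the size of domains. For biased rules, Damron, Petrov and Sivakoff \cite{DPS} proved that occupation takes over from any $p>0$ if $\alpha$ is close enough to $1$.

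Our three theorems rule out the stripes, give a polynomial bound on the size of domains, and locate the critical bias at $p=1/2$. We write $\be_1,\be_2$ for the basis vectors and $B_r=[-r,r]^2\cap\bZ^2$. A \emph{cluster} is a maximal nearest-neighbor connected set of sites in the same state, and diameters are measured in the $\ell^\infty$ norm. The first theorem concerns clustering.

\begin{theorem}\label{thm:cluster}
Assume $\alpha=1/2$. There are constants $c,C>0$ such that, for all $p\in(0,1)$ and $t\ge2$,
\begin{equation}\label{eq:cluster}
\P(\omega_t(\mathbf 0)\ne\omega_t(\be_1))\le C(\log t)^{-c}.
\end{equation}
In particular, if $p=1/2$, then $\omega_t$ converges in distribution, as $t\to\infty$, to the configuration that is all occupied or all empty with probability $1/2$ each.
\end{theorem}

The second theorem shows that domains grow much faster than (\ref{eq:cluster}) alone would guarantee.

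\begin{theorem}\label{thm:growth}
Assume $\alpha=1/2$ and $p\ge1/2$. There are constants $c,C>0$ such that the following holds for all large $T$, with $r=\lfloor T^{1/3}(\log T)^{-2}\rfloor$. For all $t\in[T,2T]$ outside a set of Lebesgue measure at most $CT/\log T$,
\begin{equation}\label{eq:growth1}
\P(\text{a cluster of $\omega_t$ of diameter at most $r$ meets $B_r$})\le C/\log T,
\end{equation}
and
\begin{equation}\label{eq:growth2}
\P(B_r\subset\omega_t)\ge c.
\end{equation}
\end{theorem}

The exponents in these two theorems fall short of the predicted ones, which are $t^{-1/2}$ in (\ref{eq:cluster}) and $t^{1/2}$ for the size of domains. They are, however, enough for an exact result on the bias.

\begin{theorem}\label{thm:bias}
For every $\alpha>1/2$ there is a $p_\alpha<1/2$ such that, if $p>p_\alpha$, then almost surely every site is eventually occupied forever.
\end{theorem}

Thus, for $p=1/2$, the final density is $1$ when $\alpha>1/2$ and, by symmetry, $0$ when $\alpha<1/2$.

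Stripes are stable, so they cannot be removed by a local argument. We argue as follows instead. If the total length of the interfaces decreased little between times $s$ and $s^4$, it would be a nearly conserved quantity that moves diffusively. It is evenly spread at time $s$, so at a time $t\in[s^3,s^4]$ it would still be evenly spread on the scale $\sqrt t$. By planar crossing estimates, a positive fraction of it would then lie on the boundaries of clusters of diameter $\cO(\sqrt t)$. Our main estimate says that such boundaries produce entropy at a rate of order at least $1/t$ per unit length, which is more than is available.

Several ingredients are borrowed. The use of entropy production goes back to Holley \cite{Hol} and to Guo, Papanicolaou and Varadhan \cite{GPV}. Our corner identity is a lattice form of the first variation of length; the analogous count of corners for area underlies \cite{CSS}. The crossing estimate is due to K\"ohler-Schindler and Tassion \cite{KT}. For the biased rule we use G\"artner's transform \cite{Gar}, the growth argument of \cite{vE}, and a finite-size criterion in the spirit of \cite{FSS,DPS}.

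Section 2 collects the standard facts that we need. In Section 3 we prove the main estimate, Proposition~\ref{prop:main}. Theorems~\ref{thm:cluster} and~\ref{thm:growth} are deduced from it in Section 4. Section 5 contains the proof of Theorem~\ref{thm:bias}, in which the domains supplied by Theorem~\ref{thm:growth} feed a growing nucleus. Section 6 lists some open problems.

\section{Preliminaries}

The letters $c$ and $C$ denote positive constants that may change from line to line. They are absolute in Sections 2--4 and may depend on $\alpha$ in Section 5.

\subsection{Coupling and locality}

Attach to every clock ring an independent uniform variable on $[0,1]$, and resolve a tie in favor of occupation when this variable is at most $\alpha$. This couples all versions of the process. Under the coupling, $\omega_t$ is increasing in $\omega_0$ and in $\alpha$. The same comparison holds on a finite set $A$, for as long as two processes are ordered on the outer boundary of $A$. By Harris' theorem \cite{Har}, the law of $\omega_t$ is \emph{positively associated}: any two increasing events are nonnegatively correlated.

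\begin{lemma}\label{lem:local}
Let $D\ge30t$ be a positive integer. Outside an event of probability at most $e^{-D}$, the state $\omega_t(x)$ agrees with the state obtained by running the dynamics on $x+B_D$, with all other sites kept empty.
\end{lemma}

\begin{proof}
A discrepancy can reach $x$ only along a self-avoiding path whose last $D$ clocks ring in order before time $t$. The expected number of such paths is at most $(4t)^D/D!\le e^{-D}$.
\end{proof}

Consequently, events that concern sets of sites at distance more than $2D$ from each other agree with independent events, up to an error of $e^{-D}$ per site involved. Also, the probability of a local event at time $t$ is continuous in $p$, and is the limit of the corresponding probabilities on large tori.

\subsection{Blocking at every scale}

For an integer $r\ge1$, let $\Blocked_r(t)$ be the event that every empty cluster of $\omega_t$ that meets $B_r$ is contained in $B_{3r}$.

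\begin{lemma}\label{lem:block}
There is a $c_0>0$ such that $\P(\Blocked_r(t))\ge c_0$ for $\alpha=1/2$, $p\ge1/2$, and all $r$ and $t$.
\end{lemma}

\begin{proof}
For bond percolation on $\bZ^2$, let $H(a,b)$ be the event that an open path crosses $[-a,a]\times[-b,b]$ from left to right. We use \cite[Theorem 1]{KT}: there is an increasing homeomorphism $\psi$ of $[0,1]$ such that
$$
\P(H(3r,r))\ge\psi\bigl(\P(H(r,3r))\bigr)
$$
for all $r$ and every positively associated bond percolation that is invariant under the symmetries of $\bZ^2$.

By monotonicity we may assume $p=1/2$. Declare a bond open if both its ends are empty in $\omega_t$. A square cannot have both an empty horizontal crossing and an occupied vertical crossing, and the two events are equally likely. Hence $\P(H(3r,r))\le\P(H(r,r))\le1/2$, and so $\P(H(r,3r))\le\psi^{-1}(1/2)<1$. The event $\Blocked_r(t)$ occurs if neither $[r,3r]\times[-3r,3r]$ nor any of its three rotations has an empty crossing in the short direction. By positive association, we can take $c_0=(1-\psi^{-1}(1/2))^4$.
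\end{proof}

\subsection{Interfaces}

Picture each site as the unit square centered at it. A corner of one of these squares is a \emph{vertex}. An \emph{interface edge} is the common side of two squares in different states. A vertex meets $0$, $2$ or $4$ interface edges, and in the last case we call it a \emph{crossing}.

A site is \emph{tied} if it disagrees with exactly two of its neighbors, and \emph{unstable} if it disagrees with three or four. Under the fair rule, tied sites flip at rate $1/2$, unstable sites flip at rate $1$, and no other site flips. Let $\cE(t)=2\P(\omega_t(\mathbf 0)\ne\omega_t(\be_1))$ be the expected number of interface edges per site, and let $u(t)$ be the probability that the origin is unstable. The flip of a tied site preserves the number of interface edges, and the flip of an unstable site reduces it by at least $2$. By translation invariance, $\cE$ is therefore nonincreasing, and
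\begin{equation}\label{eq:energy}
2\int_s^t u(\tau)\,d\tau\le\cE(s)-\cE(t).
\end{equation}
The same holds on a torus.

\section{Small clusters and entropy production}

In this section $\alpha=1/2$ and $p$ is arbitrary. Call an empty cluster \emph{$r$-small} if its diameter is less than $r$. Let $\cE_r(t)$ be the expected number, per site, of interface edges of $\omega_t$ that lie on the boundary of an $r$-small cluster.

\begin{prop}\label{prop:main}
There is a measurable function $\cD:[1,\infty)\to[0,2]$ such that, for $2\le s\le t$,
\begin{equation}\label{eq:budget}
\int_s^t\cD(\tau)\,d\tau\le2+2\log t\cdot\bigl(\cE(s)-\cE(t)\bigr),
\end{equation}
and, for all $t\ge1$ and all integers $r\ge1$,
\begin{equation}\label{eq:small}
\cE_r(t)\le C\bigl(r^2\,\cD(t)+r\,\cD(t)^{2/3}\bigr).
\end{equation}
\end{prop}

We work on the torus $(\bZ/n\bZ)^2$ and let $n\to\infty$ at the end. Let $f(\omega)=\P(\omega_t=\omega)$, which is positive for every $\omega$, and let $\omega^x$ be $\omega$ with the site $x$ flipped. The \emph{density} of a class of objects is their expected number in $\omega_t$ divided by $n^2$. Define
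$$
\delta(\omega,x)=
\begin{cases}
\bigl(\sqrt{f(\omega)}-\sqrt{f(\omega^x)}\bigr)^2&\text{if $x$ is tied in $\omega$},\\
f(\omega)&\text{if $x$ is unstable in $\omega$},\\
0&\text{otherwise},
\end{cases}
$$
and
$$
\cD_n(t)=n^{-2}\sum_{\omega,x}\delta(\omega,x),\qquad \cD(t)=\liminf_{n\to\infty}\cD_n(t).
$$
Clearly $\cD_n\le2$. Note that $x$ is tied in $\omega$ if and only if it is tied in $\omega^x$, and that in this case
\begin{equation}\label{eq:onestep}
f(\omega)\le2f(\omega^x)+2\delta(\omega,x).
\end{equation}

\subsection{The entropy bound}

\begin{proof}[Proof of (\ref{eq:budget})]
Let $S=-n^{-2}\sum_\omega f(\omega)\log f(\omega)\in[0,\log2]$. If $\kappa(\omega,x)$ denotes the flip rate, then
$$
\frac{dS}{dt}=n^{-2}\sum_{\omega,x}\kappa(\omega,x)f(\omega)\log\frac{f(\omega)}{f(\omega^x)}.
$$
For tied sites, pair $(\omega,x)$ with $(\omega^x,x)$ and use $(a-b)\log(a/b)\ge4(\sqrt a-\sqrt b)^2$. These terms contribute at least $\cD_n-u$, where $u$ now refers to the torus. By the log-sum inequality, unstable sites contribute at least $u\log(u/u')$, where $u'$ is the sum of $n^{-2}f(\omega^x)$ over the unstable pairs. As $u'\le1$, this is at least $u\log u$. Hence, at time $\tau\ge1$,
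$$
\cD_n\le\frac{dS}{d\tau}+u+u\log\frac1u\le\frac{dS}{d\tau}+(1+2\log\tau)\,u+\tau^{-2},
$$
where we used $u\log(1/u)\le u\log M+1/M$ with $M=\tau^2$. Integrate over $[s,t]$, apply (\ref{eq:energy}), and let $n\to\infty$ using Fatou's lemma.
\end{proof}

\subsection{Crossings are rare}

A flip near a crossing may split or merge clusters, so we first bound the density $\chi_n$ of crossings.

\begin{lemma}\label{lem:cross}
For all integers $1\le k<n/10$, we have $\chi_n\le8k\cD_n+Ck^{-2}$.
\end{lemma}

\begin{proof}
From a crossing, follow the interface in one of the four directions until the first vertex at which it turns or meets a crossing. Call this segment an \emph{arm}. Two crossings, all of whose arms are longer than $k$, are at $\ell^\infty$-distance more than $k$. Otherwise an arm of one would pass through the other, or through an arm of the other, and would end there. Such crossings therefore have density at most $Ck^{-2}$.

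Now let $v$ be a crossing of $\omega$ with an arm of length $m\le k$. The arm separates two lines of $m$ sites each, and at least one of the two lines changes its state at the far end of the arm. Choose the arm and such a line. There are $8$ possibilities, related by lattice symmetries, and it suffices to treat one. So let $v=(1/2,1/2)$, and suppose that for some $b\in\{0,1\}$,
\begin{gather*}
\omega(-i,0)=b,\quad\omega(-i,1)=1-b\qquad(0\le i<m),\\
\omega(1,1)=b,\qquad\omega(1,0)=\omega(-m,0)=1-b.
\end{gather*}
Put $x_i=(-i,0)$, and let $\omega^{(i)}$ be $\omega$ with $x_0,\dots,x_{i-1}$ flipped. In $\omega^{(i)}$, the site $x_i$ disagrees with its north and east neighbors, so it is tied or unstable. For $i=m-1$ it also disagrees with its west neighbor. If $j\le m-1$ is the first index for which $x_j$ is unstable in $\omega^{(j)}$, then by the triangle and Cauchy--Schwarz inequalities,
\begin{equation}\label{eq:path}
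f(\omega)\le\Bigl(\sum_{i=0}^j\sqrt{\delta(\omega^{(i)},x_i)}\Bigr)^2\le k\sum_{i=0}^j\delta(\omega^{(i)},x_i).
\end{equation}
The pair $(\omega^{(i)},x_i)$ determines $(\omega,v)$. Indeed, if we move east from $x_i+\be_2$, the state first changes at the site northeast of $v$. This identifies $v$, and hence the flipped sites. Summing (\ref{eq:path}) over all $(\omega,v)$ thus gives a density of at most $k\cD_n$ for each of the $8$ possibilities.
\end{proof}

\subsection{The corner identity}

Let $A$ be a finite empty cluster and $d=(d_1,d_2)\in\{-1,1\}^2$. The pair $(x,d)$ is
\begin{itemize}
\item a \emph{convex corner} of $A$ if $x\in A$, while $x+d_1\be_1$ and $x+d_2\be_2$ are not in $A$;
\item a \emph{concave corner} of $A$ if $x\notin A$, while $x-d_1\be_1$, $x-d_2\be_2$ and $x-d$ are in $A$.
\end{itemize}
A vertex is \emph{straight} for $A$ if exactly two of the four squares around it belong to $A$, and these two share a side.

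\begin{lemma}\label{lem:identity}
The perimeter of $A$ is the number of its corners plus the number of its straight vertices. For every $z\in\bR^2$, the number of straight vertices equals
\begin{equation}\label{eq:identity}
\sum_{(x,d)\text{ convex}}(x-z)\cdot d\;-\sum_{(x,d)\text{ concave}}(x-z)\cdot d.
\end{equation}
\end{lemma}

\begin{proof}
Decompose the boundary of $A$ into closed lattice polygons, oriented with $A$ on the left. Where two squares of $A$ meet only at a vertex, let the polygons turn left. Convex corners then correspond to left turns, at the vertex $v=x+d/2$, and concave corners to right turns, at $v=x-d/2$. The remaining vertices of the polygons are the straight ones, which proves the first claim.

Let $a_v$ and $b_v$ be the unit steps by which a polygon enters and leaves $v$. Then $a_v-b_v$ equals $d$ at a convex corner, $-d$ at a concave corner, and $0$ at a straight vertex. Summation by parts shows that $\sum_v(v-z)\cdot(a_v-b_v)$ is the perimeter. As $d\cdot d/2=1$, passing from $v$ to $x$ lowers the term of each corner by $1$, and this gives (\ref{eq:identity}).
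\end{proof}

The point of (\ref{eq:identity}) is that most of its terms change sign when $x$ is flipped.

\begin{proof}[Proof of (\ref{eq:small})]
Assume $n>10r$. Call a corner $(x,d)$ \emph{regular} if $x+d_1\be_1$ and $x+d_2\be_2$ are occupied, while $x-d_1\be_1$, $x-d_2\be_2$ and $x-d$ are empty. Let $\sigma$, $\rho$ and $\iota$ be the densities of straight vertices, regular corners and irregular corners of $r$-small clusters. We prove three inequalities among them.

First consider an irregular corner $(x,d)$. Either $x$ is unstable, or the corner is convex, $x$ is tied and $x-d$ is occupied. In the latter case, flipping $x$ creates a crossing at $x-d/2$. By (\ref{eq:onestep}),
\begin{equation}\label{eq:irregular}
\iota\le C(\cD_n+\chi_n).
\end{equation}

Next let $(x,d)$ be a regular convex corner of a cluster $A$ of $\omega$. Then $x$ is tied, and $d$ is determined by $(\omega,x)$. The set $A\setminus\{x\}$ is a cluster of $\omega^x$, has the same bounding rectangle as $A$, and has $(x,d)$ as a regular concave corner. Every regular concave corner arises in this way exactly once. Regular corners of $r$-small clusters therefore come in pairs, and we write $\sum^*$ for the sum over these pairs.

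Apply Lemma~\ref{lem:identity} to each $r$-small cluster, with $z$ the center of its bounding rectangle, and take expectations. Every term in (\ref{eq:identity}) has absolute value at most $r$, and the two members of a pair contribute opposite terms. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:straight}
\sigma\le r\,n^{-2}\sum\nolimits^*|f(\omega)-f(\omega^x)|+r\iota\le r\sqrt{2\rho\,\cD_n}+r\iota.
\end{equation}

Finally, for each pair, one of the two configurations has a straight vertex of the cluster next to $x$. To see this, take $d=(1,1)$ and look at the northwest vertex of the square $x$. If the site $x+(-1,1)$ is occupied, this vertex is straight for $A$. If the site is empty, the vertex is straight for $A\setminus\{x\}$. A straight vertex is used in this way by a bounded number of pairs, so (\ref{eq:onestep}) gives
\begin{equation}\label{eq:regular}
\rho=n^{-2}\sum\nolimits^*\bigl(f(\omega)+f(\omega^x)\bigr)\le C(\sigma+\cD_n).
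\end{equation}

From (\ref{eq:irregular})--(\ref{eq:regular}) and Lemma~\ref{lem:cross},
$$
\sigma+\rho+\iota\le C(r^2\cD_n+r\chi_n)\le C\bigl(r^2\cD_n+rk\cD_n+rk^{-2}\bigr).
$$
By Lemma~\ref{lem:identity}, the left side is the density of boundary edges of $r$-small clusters, which tends to $\cE_r(t)$ as $n\to\infty$. Take the lower limit in $n$ with $k$ fixed. Then choose $k=\lceil\cD(t)^{-1/3}\rceil$, or let $k\to\infty$ if $\cD(t)=0$.
\end{proof}

\section{The fair rule}

We return to $\bZ^2$ and keep $\alpha=1/2$. In the first two subsections we prove Theorem~\ref{thm:cluster}, and in the third Theorem~\ref{thm:growth}.

\subsection{Transport of interfaces}

Fix a smooth function $\phi\ge0$ on $\bR^2$, supported in $[-1/2,1/2]^2$, with integral $1$. For an integer $r\ge10$, put $\phi_r(y)=r^{-2}\phi(y/r)$. Let $W_t$ be the sum of $\phi_r$ over the midpoints of the interface edges of $\omega_t$. This is a local average of the amount of interface.

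\begin{lemma}\label{lem:transport}
For $1\le s\le t$,
$$
\E\,|W_t-\cE(s)|\le C\Bigl(\cE(s)-\cE(t)+\frac{t}{r^2}\,\cE(s)+\frac{\sqrt t}{r^2}+\frac sr\Bigr).
$$
\end{lemma}

\begin{proof}
We have $\E W_s=\cE(s)+\cO(1/r)$, and Lemma~\ref{lem:local} gives $\operatorname{Var}W_s\le Cs^2/r^2$. It remains to bound $\E|W_t-W_s|$.

Only flips in $B_r$ matter. The flip of an unstable site changes $W$ by $\cO(r^{-2})$, so by (\ref{eq:energy}) these flips contribute at most $C(\cE(s)-\cE(t))$.

Let $\Delta_x$ be the change in $W$ caused by the flip of a tied site $x$. If $x$ disagrees with two opposite neighbors, then $\Delta_x=\cO(r^{-4})$. If it disagrees with $x+d_1\be_1$ and $x+d_2\be_2$, then
$$
\Delta_x=-d\cdot\nabla\phi_r(x+d/2)+\cO(r^{-4}).
$$
In both cases $\Delta_x=\cO(r^{-3})$. The total change due to tied flips during $[s,t]$ is the time integral of $\frac12\sum_{x\text{ tied}}\Delta_x$, plus a martingale with variance at most $Ct\,r^2r^{-6}$. The martingale accounts for the term $\sqrt t/r^2$.

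To estimate the integrand, let $\Sigma$ be the sum of $d\cdot\nabla\phi_r(x+d/2)$ over all pairs $(x,d)$ such that $x$ disagrees with both $x+d_1\be_1$ and $x+d_2\be_2$. Let $N$ and $U$ be the numbers of interface edges and of unstable sites in $[-2r,2r]^2$. Then
$$
\Bigl|\Sigma+\sum_{x\text{ tied}}\Delta_x\Bigr|\le Cr^{-4}N+Cr^{-3}U.
$$
Fix a vertex $v$. The sum of the vectors $d$ over the pairs with $x+d/2=v$ is minus the sum of the unit vectors that point from $v$ along its interface edges. This is immediate in each of the possible cases: no edges, a straight interface, a turn, and a crossing. Therefore
$$
\Sigma=\sum_{\text{interface edges }vv'}\bigl(\nabla\phi_r(v')-\nabla\phi_r(v)\bigr)\cdot(v'-v),
$$
and $|\Sigma|\le Cr^{-4}N$. At time $\tau\in[s,t]$, the integrand thus has expected absolute value at most $Cr^{-2}\cE(s)+Cr^{-1}u(\tau)$. Integrating and using (\ref{eq:energy}) ends the proof.
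\end{proof}

\subsection{Clustering}

\begin{proof}[Proof of Theorem~\ref{thm:cluster}]
By symmetry we may assume $p\ge1/2$. Fix $s\ge3$ and let $\Delta=\cE(s)-\cE(s^4)$. The integral of $1/t$ over $[s^3,s^4]$ is $\log s$, so by (\ref{eq:budget}) there is a $t\in[s^3,s^4]$ with
\begin{equation}\label{eq:goodtime}
t\,\cD(t)\le8\Delta+\frac2{\log s}.
\end{equation}
Let $r=\lceil K\sqrt t\rceil$, where $K\ge10$ is a constant to be chosen. By Lemma~\ref{lem:transport},
$$
\E|W_t-\cE(s)|\le C\bigl(\Delta+K^{-2}\cE(s)+s^{-1/2}\bigr).
$$
Fix $K$ so large that $CK^{-2}\le c_0/2$ here. Lemma~\ref{lem:block} then gives
\begin{equation}\label{eq:lower}
\E\bigl[W_t\,;\Blocked_r(t)\bigr]\ge\frac{c_0}2\,\cE(s)-C\Delta-Cs^{-1/2}.
\end{equation}
On the event $\Blocked_r(t)$, every edge counted in $W_t$ lies on the boundary of a $7r$-small cluster. By (\ref{eq:small}) and (\ref{eq:goodtime}),
\begin{equation}\label{eq:upper}
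\E\bigl[W_t\,;\Blocked_r(t)\bigr]\le C\cE_{7r}(t)\le C\,t\cD(t)+Ct^{-1/6}\bigl(t\cD(t)\bigr)^{2/3}\le C\Delta+\frac C{\log s}.
\end{equation}
Together, (\ref{eq:lower}) and (\ref{eq:upper}) show that $\cE(s)\le C_1(\Delta+1/\log s)$ for an absolute constant $C_1>1$. In other words,
$$
\cE(s^4)\le(1-1/C_1)\,\cE(s)+1/\log s.
$$
Along the times $s_j=3^{4^j}$, the quantity $\cE(s_j)$ therefore decays exponentially in $j$. As $\cE$ is nonincreasing, (\ref{eq:cluster}) follows. In particular, $\omega_t$ is constant on any fixed box with probability tending to $1$, and for $p=1/2$ the two constants are equally likely.
\end{proof}

\subsection{Domain growth}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
By (\ref{eq:budget}), the set of $t\in[T,2T]$ with $\cD(t)>(\log T)^2/T$ has measure at most $CT/\log T$. Let $t$ lie outside this set.

An empty cluster that is $2^j$-small but not $2^{j-1}$-small has perimeter at least $2^j$. A $7r$-small cluster that meets $B_r$ is contained in $B_{8r}$. By (\ref{eq:small}), the expected number of $7r$-small clusters that meet $B_r$ is therefore at most
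\begin{equation}\label{eq:count}
Cr^2\sum_{j\ge0:\,2^j\le14r}2^{-j}\cE_{2^j}(t)\le C\bigl(r^3\cD(t)+r^2\cD(t)^{2/3}\log r\bigr)\le C(\log T)^{-5/3}.
\end{equation}
Exchanging the two states does not change $\cD$, so the same bound holds for occupied clusters. This proves (\ref{eq:growth1}). If $\Blocked_r(t)$ occurs and no $7r$-small empty cluster meets $B_r$, then $B_r$ has no empty sites. So (\ref{eq:growth2}) follows from (\ref{eq:count}) and Lemma~\ref{lem:block}.
\end{proof}

\section{The biased rule}

This section is devoted to Theorem~\ref{thm:bias}. By monotonicity, we may fix $\alpha\in(1/2,1)$. Put $\gamma=\sqrt{\alpha/(1-\alpha)}>1$. We first show that occupied rectangles persist for an exponentially long time. Next we grow a nucleus at $p=1/2$, and then we extend the conclusion to slightly smaller $p$.

\subsection{Corners of rectangles}

Let $Q=\{0,1,2,\dots\}^2$. A \emph{diagram} is a finite set $\lambda\subset Q$ such that $x\in\lambda$ whenever $x\in Q$ and $x\le y$ coordinatewise for some $y\in\lambda$. If $\omega_0=Q\setminus\lambda_0$ for a diagram $\lambda_0$, then $\omega_t=Q\setminus\lambda_t$ for a diagram $\lambda_t$. Each minimal site of $Q\setminus\lambda_t$ is added to $\lambda_t$ at rate $1-\alpha$, and each maximal site of $\lambda_t$ is removed at rate $\alpha$. We call this, or any rotation or translation of it, a \emph{quadrant process}.

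\begin{lemma}\label{lem:quadrant}
There is an integer $K=K(\alpha)\ge1$ such that the following holds for all integers $m,R\ge1$.
\begin{enumerate}
\item If $\lambda_0=\emptyset$, then $\P(\lambda_t\not\subset[0,m)^2\text{ for some }t\le T)\le T\gamma^{-m}$.
\item If $\lambda_0\subset[0,2R]^2$ and $T\ge KR$, then $\P(\lambda_T\not\subset[0,m)^2)\le C\gamma^{-m}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $|x|=x_1+x_2$ and $Y(\lambda)=\sum_{x\in\lambda}\gamma^{|x|}$. Let $h$ be the indicator of $Q\setminus\lambda$. The expression
$$
h(x)-h(x-\be_1)-h(x-\be_2)+h(x-\be_1-\be_2)
$$
equals $1$ if $x$ is minimal in $Q\setminus\lambda$, equals $-1$ if $x-\be_1-\be_2$ is maximal in $\lambda$, and vanishes otherwise. Write $h$ as the indicator of $Q$ minus that of $\lambda$, multiply by $\gamma^{|x|}$ and sum over $x$. This gives
$$
\sum_{x\text{ minimal}}\gamma^{|x|}-\gamma^2\sum_{x\text{ maximal}}\gamma^{|x|}=1-(\gamma-1)^2Y(\lambda).
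$$
Since $\alpha=(1-\alpha)\gamma^2$, the generator $\mathcal L$ of $\lambda_t$ satisfies
$$
\mathcal LY=(1-\alpha)\bigl(1-(\gamma-1)^2Y\bigr).
$$
If $\lambda\not\subset[0,m)^2$, then $Y(\lambda)\ge\gamma^m$. The first claim follows from $\mathcal LY\le1$ by optional stopping. The second follows from Markov's inequality, as $\E Y(\lambda_T)\le e^{-cT}Y(\lambda_0)+C$ and $Y(\lambda_0)\le(2R+1)^2\gamma^{4R}$.
\end{proof}

For a rectangle $A$ with at least $4m$ sites on each side, let $A^{(m)}$ be $A$ with its four $m\times m$ corner squares removed. A \emph{horizontal strip} of $B_R$ is a union of consecutive full rows of $B_R$, and its \emph{width} is the number of rows. Vertical strips are defined in the same way.

\begin{lemma}\label{lem:rect}
Let $\omega_0$ be deterministic.
\begin{enumerate}
\item If $A\subset\omega_0$, then with probability at least $1-4T\gamma^{-m}$ we have $A^{(m)}\subset\omega_t$ for all $t\le T$.
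\item If $\omega_0$ contains a horizontal and a vertical strip of $B_R$, both of width at least $4m$, and $T\ge KR$, then $B_R^{(m)}\subset\omega_T$ with probability at least $1-CT\gamma^{-m}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first claim we may take $\omega_0=A$. Run four quadrant processes with the same clocks, one at each corner of $A$, started from empty diagrams. As long as the diagrams stay within the corner squares, $\omega_t$ is the intersection of the four processes. Now apply part 1 of Lemma~\ref{lem:quadrant}.

For the second claim, apply the first to the two strips. Except with probability $8T\gamma^{-m}$, the middle row of one and the middle column of the other stay occupied until time $T$. The rest of $B_R$ consists of four rectangles. Let $F$ be one of them, and consider the quadrant process at the corresponding corner of $B_R$, started from the diagram $F$. On two sides of the outer boundary of $F$, the process $\omega_t$ is occupied. On the other two, the quadrant process is empty. Hence $\omega_t$ dominates the quadrant process on $F$ up to time $T$, and part 2 of Lemma~\ref{lem:quadrant} applies.
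\end{proof}

\subsection{Growth of a nucleus}

In this subsection $p=1/2$. For a large integer $R$, let $m=m_R=\lceil(\log R)^2\rceil$ and $T_R=KR^2$, and define
$$
\Nucleus_R=\bigl\{B_R^{(m)}\subset\omega_{T_R}\bigr\}.
$$
Let $\Seeds_R$ be the event that, for some integers $y,y'\in[-R/2,R/2]$, the four translates of $B_{2m}$ centered at $(\pm R,y)$ and $(y',\pm R)$ are occupied at time $T_R$.

\begin{lemma}\label{lem:seeds}
For all large $R$, we have $\P(\Seeds_R^c)\le R^{-20}$.
\end{lemma}

\begin{proof}
First run the fair rule. By Theorem~\ref{thm:growth}, there is a time $s\in[\sqrt R,2\sqrt R]$ at which $B_{3m}$ is occupied with probability at least $c$. By positive association, the two translates of $B_{3m}$ centered at $(\pm R,y)$ are both occupied at time $s$ with probability at least $c^2$. Let $y$ range over the multiples of $\lceil R^{3/4}\rceil$ in $[-R/2,R/2]$, and use Lemma~\ref{lem:local} with $D=\lfloor R^{3/4}/4\rfloor$. The probability that no $y$ succeeds is at most $\exp(-cR^{1/4})$, and the same holds for $y'$.

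By monotonicity, the squares we have found are also occupied at time $s$ under the biased rule. By the Markov property and part 1 of Lemma~\ref{lem:rect}, the concentric translates of $B_{2m}$ are still occupied at time $T_R$, except with probability $CR^2\gamma^{-m}$.
\end{proof}

\begin{lemma}\label{lem:nucleus}
There are integers $t_j\to\infty$ such that $\P(B_{t_j}\subset\omega_{t_j})\to1$.
\end{lemma}

\begin{proof}
On $\Nucleus_R\cap\Seeds_R$, the configuration at time $T_R$ contains a horizontal and a vertical strip of $B_{R+1}$ of width $4m+1$. As $T_{R+1}-T_R\ge K(R+1)$, part 2 of Lemma~\ref{lem:rect} and Lemma~\ref{lem:seeds} give, for large $R$,
\begin{equation}\label{eq:step}
\P(\Nucleus_R\setminus\Nucleus_{R+1})\le2R^{-20}.
\end{equation}
The event $\Seeds_R$ is increasing in $\omega_0$, so (\ref{eq:step}) remains true if we condition on $B_{R_0}\subset\omega_0$. Under this conditioning, $\Nucleus_{R_0}$ has probability at least $3/4$ for a large fixed $R_0$, by part 1 of Lemma~\ref{lem:rect}. Summing (\ref{eq:step}) and removing the conditioning, we get
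$$
\P(\Nucleus_R)\ge c\qquad\text{for all }R\ge R_0.
$$

Now let $R$ be large, and consider the translates of $\Nucleus_R$ by $iR^3\be_1$, $1\le i\le R$. By Lemma~\ref{lem:local} with $D=\lfloor R^3/4\rfloor$, at least one of them occurs, except with probability $e^{-cR}$. Put $R'=4R^4$. By (\ref{eq:step}), except with probability $CR^{-18}$, each translate that occurs is followed by the same translate of $\Nucleus_{R'}$. That event makes the origin occupied at time $t=T_{R'}=16KR^8$. Thus $\P(\omega_t(\mathbf 0)=0)\le CR^{-18}$, and a union bound gives $\P(B_t\not\subset\omega_t)\le CR^{-2}$.
\end{proof}

\subsection{A finite-size criterion}

\begin{lemma}\label{lem:criterion}
There is an integer $M_0=M_0(\alpha)$ with the following property, for every $p$. If
\begin{equation}\label{eq:criterion}
\P(B_{r_0}\not\subset\omega_{s_0})\le\frac1{4M_0}
\end{equation}
for some integer $r_0\ge M_0$ and some time $s_0\le3Kr_0$, then almost surely every site is eventually occupied forever.
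\end{lemma}

\begin{proof}
Take $M_0\ge3$ and define
$$
M_k=2^kM_0,\qquad r_{k+1}=M_kr_k,\qquad s_{k+1}=s_k+2Kr_{k+1}.
$$
Then $s_k\le3Kr_k$ and $r_k\ge M_k$, so that $r_{k+1}\le r_k^2$. Let $\epsilon_k=\P(B_{r_k}\not\subset\omega_{s_k})$. We show by induction that $\epsilon_k\le1/(4M_k)$.

A horizontal strip of $B_{2r_{k+1}}$ of width $2r_k+1$ is covered by $2M_k$ translates of $B_{r_k}$. By the induction hypothesis, it is occupied at time $s_k$ with probability at least $1/2$. Consider the strips centered at the heights $y\in200Kr_k\bZ$ with $|y|\le r_{k+1}$, and use Lemma~\ref{lem:local} with $D=90Kr_k$. The probability that none of them is occupied at time $s_k$ is at most $e^{-cM_k}+Cr_k^4e^{-r_k}$. The same holds for vertical strips. Part 2 of Lemma~\ref{lem:rect}, with $R=2r_{k+1}$ and $m=\lfloor r_k/2\rfloor$, now gives
$$
\epsilon_{k+1}\le2e^{-cM_k}+Cr_k^4e^{-cr_k}.
$$
If $M_0$ is large enough, the right side is at most $1/(4M_{k+1})$, which completes the induction.

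By part 1 of Lemma~\ref{lem:rect}, the box $B_{r_k/2}$ is occupied throughout $[s_k,s_{k+1}]$, except with probability $\epsilon_k+Cr_k^2e^{-cr_k}$. These probabilities are summable, and the Borel--Cantelli lemma ends the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bias}]
By Lemma~\ref{lem:nucleus}, at $p=1/2$ the inequality (\ref{eq:criterion}) holds strictly with $r_0=s_0=t_j$ for a large $j$. Its left side is continuous and nonincreasing in $p$. So there is a $p_\alpha<1/2$ such that it holds for all $p>p_\alpha$, and Lemma~\ref{lem:criterion} applies.
\end{proof}

\section{Open problems}

The first question asks for the predicted rate in Theorem~\ref{thm:cluster}.

\begin{question}
For $\alpha=p=1/2$, is $\cE(t)$ of order $t^{-1/2}$? Does it at least decay as a power of $t$?
\end{question}

Our argument gains a constant factor only between times $s$ and $s^4$. The reason is Lemma~\ref{lem:local}, which allows information to travel at linear speed, and any substantial improvement of that lemma would be of interest. The next question is the two-dimensional case of a well-known conjecture \cite{Mor1,Mor2}, which our results do not settle.

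\begin{question}
For $\alpha=1/2$ and every $p>1/2$, is every site eventually occupied forever?
\end{question}

By Theorem~\ref{thm:cluster}, every weak limit point of $\omega_t$ in this case is a mixture of the two constant states. It is not known that the empty state gets weight $0$.

\begin{question}
Let $p_c(\alpha)$ be the infimum of the densities from which occupation takes over. Is $p_c(\alpha)>0$ for all $\alpha<1$? Does $p_c(\alpha)\to1/2$ as $\alpha\downarrow1/2$?
\end{question}

Lemma~\ref{lem:block} and the corner identity are both planar, so the last question will need other tools.

\begin{question}
Which of our theorems remain true for the majority dynamics on $\bZ^d$, $d\ge3$?
\end{question}

\end{document}
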